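\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\title{Sampling Conditionally on System Failure\\ via Self-Certifying Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study generalized splitting for a monotone system of independent components that is accessible only through its structure function. We prove that the tails of the number of particles are controlled by the mean numbers of particles at the successive levels, and that the largest of these means can be bounded rigorously from a short run. The result is an algorithm that estimates the failure probability $\ell$, and samples conditionally on failure, with a guaranteed error on every monotone system. It needs no tuning, no mixing assumption and no knowledge of the system. Its cost is polynomial in $\log(1/\ell)$ and in one parameter of the reliability curve, and no black-box method can avoid a polynomial dependence on that parameter. As an application we obtain a fully polynomial randomized approximation scheme for the unreliability of an arbitrary hypergraph, for which the best bounds known to us were quasi-polynomial. For hypergraphs we also give an exact sampler whose expected cost does not depend on the failure probabilities.
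\end{abstract}

\section{Introduction}

We consider a system with components $E=\{1,\dots,d\}$, in which component $e$ fails with probability $p_e\in(0,1)$, independently of the others. Let $X\subseteq E$ be the set of failed components. The system is described by a function $\Phi$ that equals $1$ on the sets whose failure brings the system down, and $0$ on the other sets. We assume that the system is \emph{monotone}: $\Phi(F)\le\Phi(F')$ whenever $F\subseteq F'$, with $\Phi(\emptyset)=0$ and $\Phi(E)=1$. The aim is to estimate the failure probability and to sample from the conditional law,
\begin{equation}\label{eq:target}
\ell=\PP(\Phi(X)=1),\qquad \QQ(\cdot)=\PP(X\in\cdot\mid \Phi(X)=1),
\end{equation}
when $\ell$ is far too small for crude simulation. We may evaluate $\Phi$ on any set, but we know nothing else about it.

The standard example is a network with unreliable links, which is down when it is disconnected. Computing $\ell$ is then \#P-hard (Provan and Ball 1983). If a link can join any number of nodes, as a bus or a broadcast channel does, the network is a hypergraph. If links that share a duct or a power supply fail together, it is a hedge graph.

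A popular general method for such problems is the \emph{generalized splitting} (GS) algorithm of Botev and Kroese (2012), applied to networks by Botev et al.\ (2013). Botev and L'Ecuyer (2019) bounded the error of GS as a conditional sampler in terms of the moments of the number $M$ of states produced by one trial. They proposed to assess convergence by estimating these moments from the output. Two questions remain. The first, which they raise, is how the moments grow with the size of the problem. The second is whether the estimates can be trusted. A failure mode that no trial has visited leaves no trace in the empirical moments, and for an unstructured event it takes about $1/\ell$ evaluations to exclude such a mode.

Existing analyses of splitting do not answer these questions. Some are asymptotic for a fixed model (Glasserman et al.\ 1999, Dean and Dupuis 2009, C\'erou et al.\ 2019). Others assume a known spectral gap at every level (see Le Fay et al.\ 2026), which is hard to secure when a network can fail along many different cuts. Monotonicity has been used to obtain conservative bounds on $\ell$ by enclosing the failure set (Bousquet 2012, Arief et al.\ 2021).

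Polynomial guarantees have come instead from algorithms designed for particular systems. Karp and Luby (1985) treat systems given by an explicit list of cuts. Karger (1999) gave a fully polynomial randomized approximation scheme (FPRAS) for graphs, and the running time is now almost linear (Cen et al.\ 2025). For a hypergraph with $v$ nodes and $d$ hyperedges, Cen et al.\ (2024) obtained time $d^{O(\log v)}$, and time $d\,v^{O(\log^2 v)}$ with an extra additive error. We know of no earlier polynomial bound.

In this paper we answer both questions for monotone systems. Let $u(t)$ be the failure probability when every $p_e$ is replaced by $p_e^{\,t}$, so that $u(0)=1$ and $u(1)=\ell$. Define
\begin{equation}\label{eq:R}
R:=\sup_{0\le t\le1}\frac{u(t)}{\ell^{\,t}},\qquad L:=1+\log_2(1/\ell).
\end{equation}
We call $R$ the \emph{excess} of the system. It measures how far the curve $u$ rises above the exponential with the same endpoints. We give a version of GS that, on \emph{every} monotone system and with probability at least $1-\delta$, returns $\ell$ within relative error $\varepsilon$ after
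\[
O\big(R^2L^2(L+\varepsilon^{-2})\log(2L/\delta)\big)
\]
evaluations of $\Phi$. It also samples from $\QQ$, at a cost logarithmic in the inverse of the total variation (TV) error. The algorithm is not told $R$ or $L$, and it decides from its own output when to stop. We show that any method needs $\Omega(R)$ evaluations in the worst case.

The excess is polynomial for systems with polynomially many minimal cuts, for graphs, and for hypergraphs. One generic algorithm therefore has polynomial cost in the settings of Karp and Luby and of Karger, without being shown the cuts or the graph, and it is also an FPRAS for hypergraph unreliability. For hedge graphs its cost is quasi-polynomial, and a standard complexity hypothesis rules out a polynomial bound.

Several ingredients are classical. The repair process that we split is due to Elperin et al.\ (1991), and splitting was applied to it by Murray et al.\ (2013). Its key property is the ``new better than used'' inequality of reliability theory (Barlow and Proschan 1975). Branching estimators were analyzed by Aldous and Vazirani (1994) for search, and by Karger (2017) for graph unreliability. The new step is to turn this inequality into a bound that the simulation can verify by itself.

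Section~\ref{sec:gs} describes GS for monotone systems, and Section~\ref{sec:alg} gives the self-certifying algorithms. Section~\ref{sec:conv} states the general results, and Section~\ref{sec:net} applies them to networks. The theorems are proved in the appendix.

\section{Background on Generalized Splitting}\label{sec:gs}

Put $w_e=\ln(1/p_e)$, and give the components independent exponential \emph{repair times} $Y_e$ with rates $w_e$. The set still failed at time $t$ is $X(t)=\{e:Y_e>t\}$. Thus $X(1)$ has the law of $X$, and $u(t)=\PP(\Phi(X(t))=1)$. The importance function is the time at which the system starts to work.

We use $\tau$ equally spaced levels $\gamma_l=l/\tau$ and splitting factor $2$. The Markov kernel at level $l$ keeps the repair times that are at most $\gamma_l$, and replaces each of the others by $\gamma_l$ plus a fresh exponential variable. This kernel preserves the law of the repair times given $\Phi(X(\gamma_l))=1$. It never undoes a repair, so it does not mix at all. Only the sets $X(\gamma_l)$ need to be stored, which gives Algorithm~\ref{alg:trial}.

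\begin{algorithm}[H]
\caption{One GS trial with $\tau$ levels}\label{alg:trial}
\begin{algorithmic}
\STATE $\mathcal X_0\leftarrow\{E\}$
\FOR{$l=1$ \TO $\tau$}
\STATE $\mathcal X_l\leftarrow$ the empty list
\FORALL{$F\in\mathcal X_{l-1}$, two times independently}
\STATE form $F'$ by keeping each $e\in F$ independently with probability $p_e^{1/\tau}$
\STATE if $\Phi(F')=1$, add $F'$ to $\mathcal X_l$
\ENDFOR
\ENDFOR
\RETURN the list $\mathcal X_\tau$ and the counts $M_l=|\mathcal X_l|$, $l=0,\dots,\tau$
\end{algorithmic}
\end{algorithm}

A trial evaluates $\Phi$ exactly $2(M_0+\dots+M_{\tau-1})$ times. We measure cost by these evaluations. For rational $p_e$, the required coins can be tossed exactly in expected polynomial time, by revealing the digits of a uniform $U$ until the inequality $U^\tau<p_e$ is decided. We write
\[
M:=M_\tau,\qquad a_l:=\EE[M_l],\qquad A:=\max_{0\le l\le\tau}a_l\ \ge\ a_0=1 .
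\]

\begin{lemma}\label{lem:mean}
We have $a_l=2^l u(l/\tau)$, and in particular $a_\tau=2^\tau\ell$. If $H(\mathcal S)$ is the number of members of $\mathcal X_\tau$ that lie in a family $\mathcal S$, then $\EE[H(\mathcal S)]=a_\tau\QQ(\mathcal S)$. Moreover $A\le R\max(1,a_\tau)$, and $A\ge R/2$ if $a_\tau\ge1$.
\end{lemma}

The first two statements are the usual unbiasedness of GS (L'Ecuyer et al.\ 2018). Along each of the $2^l$ possible lines of descent the sets are distributed as $X(\gamma_1),\dots,X(\gamma_l)$, and by monotonicity the line survives if and only if $\Phi(X(\gamma_l))=1$. Next, \eqref{eq:R} gives $a_l\le R(2^\tau\ell)^{l/\tau}$. Finally, if $\ell\ge2^{-\tau}$ and $\gamma_{l-1}\le t\le\gamma_l$, then $u(t)\ell^{-t}\le2^lu(\gamma_{l-1})=2a_{l-1}$.

\section{Sampling Conditionally on Failure}\label{sec:alg}

A \emph{batch} of size $n$ consists of $n$ new independent trials. We write $\bar M_l$ for the average of $M_l$ over the batch, and define
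\begin{equation}\label{eq:Ahat}
\hat A:=2\max_{0\le l\le\tau}\bar M_l .
\end{equation}
We will see that $\hat A$ is an upper confidence bound for $A$, and that $\tau A$ plays the role of an upper bound on $M$. Algorithm~\ref{alg:est} increases the number of levels until a trial returns a few states on average. At each stage, a small batch determines how large the following batches must be.

\begin{algorithm}[H]
\caption{Self-certifying estimation of $\ell$}\label{alg:est}
\begin{algorithmic}
\REQUIRE $\varepsilon,\delta\in(0,1)$
\FOR{$\tau=1,2,\dots$}
\STATE $\kappa\leftarrow\ln(14\tau^3/\delta)$
\STATE run a batch of size $\lceil48\tau\kappa\rceil$ and compute $\hat A$ from it by \eqref{eq:Ahat}
\STATE run a second batch, of size $\lceil48\tau\kappa\hat A\rceil$
\IF{$\bar M_\tau\ge2$ in the second batch}
\STATE run a third batch, of size $\lceil48\tau\kappa\hat A/\varepsilon^2\rceil$
\RETURN $\tau$, $\hat A$, and $\hat\ell=2^{-\tau}\bar M_\tau$ computed from the third batch
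\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

A state chosen from a single trial does not have law $\QQ$, because trials with many states are under-represented. Algorithm~\ref{alg:sample} corrects this by rejection.

\begin{algorithm}[H]
\caption{Sampling from $\QQ$}\label{alg:sample}
\begin{algorithmic}
\REQUIRE $\eta\in(0,1/2]$, and $\tau,\hat A$ from Algorithm~\ref{alg:est}
\STATE $b\leftarrow4\tau\hat A\ln(2/\eta)$
\REPEAT
\STATE run Algorithm~\ref{alg:trial} and accept the trial with probability $\min(1,M/b)$
\UNTIL{a trial is accepted}
\RETURN a uniformly chosen member of its list $\mathcal X_\tau$
\end{algorithmic}
\end{algorithm}

\section{Convergence Analysis}\label{sec:conv}

All results in this section hold for every monotone system and all failure probabilities. The constants in the $O(\cdot)$ terms are absolute.

\subsection{Error Bounds Computed from the Output}

A partly repaired system is less likely to stay down for a given time than a completely failed one. Hence no particle can expect more descendants $j$ levels later than the root expects at level $j$. This gives our first result.

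\begin{theorem}[The means control the tails]\label{thm:tail}
Let $B=\tau A$. For $l\le\tau$ and $0<\theta<1/B$,
\begin{equation}\label{eq:mgf}
\EE[e^{\theta M_l}]-1\le\frac{a_l\theta}{1-B\theta}.
\end{equation}
Consequently $\EE[M_l^2]\le2Ba_l$. For a batch of size $n$, any $x>0$, and either sign,
\begin{equation}\label{eq:bern}
\PP\big(\pm(\bar M_l-a_l)\ge x\big)\le\exp\Big(-\frac{nx^2}{8B(a_l+x)}\Big).
\end{equation}
\end{theorem}

When $1\le a_\tau\le8$, Lemma~\ref{lem:mean} now gives $\EE[M^2]/a_\tau^2=O(RL)$. The relative second moment of $M$ is the quantity that drives the error bounds of Botev and L'Ecuyer (2019).

The constant $B$ in \eqref{eq:bern} is unknown, so it may seem that nothing has been gained for error assessment. However, at the level where $a_l$ is largest, $A$ cancels from the bound on the relative error. A number of trials proportional to $\tau$ is then enough to bound $A$ from above.

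\begin{theorem}[A certificate]\label{thm:cert}
Let $\kappa>0$. Take one batch of size $n\ge48\tau\kappa$, and put $\beta=8\tau\kappa\hat A/n$. With probability at least $1-3e^{-\kappa}$, we have $A\le\hat A$ and
\[
\big|2^{-\tau}\bar M_\tau-\ell\big|\le2^{-\tau}\Big(2\beta+\sqrt{\beta\bar M_\tau}\Big).
\]
\end{theorem}

This is a finite-sample confidence interval for $\ell$ that involves only observed quantities. It is valid for any $\tau$, however badly chosen. It also accounts for failure modes that the batch never visited.

\subsection{Cost of the Algorithms}

The next theorem is the main result.

\begin{theorem}[Guaranteed accuracy at polynomial cost]\label{thm:main}
With probability at least $1-\delta$, Algorithm~\ref{alg:est} stops after
\[
O\big(R^2L^2(L+\varepsilon^{-2})\log(2L/\delta)\big)
\]
evaluations of $\Phi$, and its output satisfies
\begin{equation}\label{eq:good}
|\hat\ell-\ell|\le\varepsilon\ell,\qquad 1<a_\tau<8,\qquad A\le\hat A\le32R .
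\end{equation}
Given any $\tau$ and $\hat A$ that satisfy \eqref{eq:good}, Algorithm~\ref{alg:sample} makes $O(R^2L^2\log(1/\eta))$ evaluations on average. The law of its output is bounded above by $\QQ/(1-\eta)$, and so is within TV distance $\eta$ of $\QQ$.
\end{theorem}

The two algorithms together thus sample with TV error at most $\delta+\eta$. The accuracy does not depend on $R$ being small: a difficult system makes the run longer, but does not make the answer less reliable. The run also reports the difficulty, since \eqref{eq:good} and Lemma~\ref{lem:mean} give $R/2\le\hat A\le32R$.

A polynomial dependence on $R$ is necessary, even for methods that are told a bound on it.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $c\ge2$ be an integer and $R_0=2^{c+3}$. There is a family of monotone systems with $d=2(c+1)^2$, $p_e=1/16$, $R\le R_0$ and $L\le4c+5$ that has the following property. Suppose that an algorithm, on each system of the family and with probability at least $3/4$, estimates $\ell$ within a factor $2$ after at most $N$ evaluations of $\Phi$. Then $N\ge R_0/32$.
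\end{theorem}

\begin{remark}[Real-valued inputs]
Theorems~\ref{thm:tail} to \ref{thm:main} hold, with the same proofs, for independent real inputs with distribution functions $G_e$ and any failure event that is preserved when inputs decrease. One starts from $(-\infty,\dots,-\infty)$. A child is formed by replacing each $x_e$ with $\max(x_e,\xi_e)$, where $\xi_e$ has distribution function $G_e^{1/\tau}$. Here $u(t)$ is the failure probability under the distribution functions $G_e^{\,t}$. Networks with random capacities are an example.
\end{remark}

\section{Application: Network Unreliability}\label{sec:net}

\subsection{Bounds on the Excess}

A \emph{cut} is a set $C$ with $\Phi(C)=1$. It is \emph{minimal} if no proper subset is a cut, and its \emph{weight} is $\sum_{e\in C}w_e$. Let $\lambda$ be the smallest weight of a cut.

\begin{theorem}[Systems with small excess]\label{thm:R}
The following bounds hold for all failure probabilities.
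\begin{enumerate}
\item[(a)] If the system has at most $c$ minimal cuts, then $R\le c$.
\item[(b)] Let $c\ge2$. If for every $\alpha\ge1$ at most $c^\alpha$ minimal cuts have weight at most $\alpha\lambda$, then $R\le c^2$.
\item[(c)] Let the components be the hyperedges of a hypergraph on $v$ nodes, and let the system be down when the working hyperedges leave at least $k$ connected pieces, where $2\le k\le v$. Then
\[
R\le\frac1k\binom v{k-1}\binom{v-1}{k-1}.
\]
In particular, $R\le\binom v2$ for disconnection.
\item[(d)] Let the links of a multigraph on $v$ nodes be divided into groups, each of which fails as one component, and let the system be down when the graph is disconnected. Then $R\le v^{\,3+\log_2(1+\log_v(1/\ell))}$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are the situations in which the methods of Karp and Luby (1985) and of Karger (1999) apply, provided that the cuts can be listed. GS needs no such list. For example, it approximately counts the satisfying assignments of a monotone formula in disjunctive normal form, in time polynomial in the size of the formula, when it is allowed only to evaluate the formula.

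Listing cuts is not feasible in (c). A complete graph with light edges, together with one heavy hyperedge that contains all nodes, has exponentially many minimal cuts of nearly the same weight. The proof of (c) uses the non-uniform contraction weights of Chandrasekaran et al.\ (2021). For $k=2$, an inequality of the form $\ell\le v^2e^{-\lambda}$ is classical for graphs and appears for hypergraphs in Cen et al.\ (2024). The proof of (d) follows the counting argument of Ghaffari et al.\ (2017).

Since $L\le1+\sum_e\log_2(1/p_e)$, the parameter $L$ is bounded by a multiple of the input length. Theorems~\ref{thm:main} and \ref{thm:R} therefore give the following result. The run can be aborted when it exceeds the stated bound.

\begin{corollary}[Hypergraph unreliability]\label{cor:fpras}
For every fixed $k\ge2$, Algorithm~\ref{alg:est} is an FPRAS for the probability that a hypergraph of arbitrary rank breaks into at least $k$ pieces. For $k=2$ it uses $O(v^4L^2(L+\varepsilon^{-2})\log(2L/\delta))$ connectivity tests.
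\end{corollary}

For hedge graphs, part (d) gives a quasi-polynomial scheme, and a polynomial one is not to be expected. With all $p_e=2^{-(d+3)}$, a factor-$2$ estimate of $\ell$ reveals the smallest number of groups in a cut. Jaffke et al.\ (2023) showed that computing this number in time $(vd)^{o(\log v/(\log\log v)^2)}$ would contradict the exponential time hypothesis. Under the randomized form of that hypothesis, the logarithmic exponent given by (d) is therefore optimal up to a factor $(\log\log v)^2$ on instances with $d$ and $L$ polynomial in $v$.

\subsection{Exact Sampling for Hypergraphs}

When the hypergraph is given explicitly, the proof of Theorem~\ref{thm:R}(c) also yields an exact sampler. It is a change of measure in the spirit of approximate zero-variance importance sampling (L'Ecuyer et al.\ 2011). We take $k=2$ and put $f(N)=N(N-1)$. For a partition of the nodes into $N$ blocks, let $r_e$ be the number of blocks that hyperedge $e$ meets. The value $\lambda$ is computed once, by a minimum cut algorithm (Klimmek and Wagner 1996).

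\begin{algorithm}[H]
\caption{One trial of the exact sampler for a hypergraph}\label{alg:exact}
\begin{algorithmic}
\STATE $t\leftarrow0$; start from the partition into $N=v$ singletons
\LOOP
\STATE $W\leftarrow\sum_{e:\,r_e\ge2}w_e$, and $\alpha_e\leftarrow w_ef(N-r_e+1)/f(N)$ for each $e$ with $r_e\ge2$
\STATE add to $t$ an exponential variable of rate $W-\lambda$ (infinite if $W=\lambda$)
\STATE if $t>1$, leave the loop
\STATE choose $e$ with probability $\alpha_e/(W-\lambda)$; with the remaining probability, \textbf{reject}
\STATE mark $e$ as working and merge the blocks that it meets
\ENDLOOP
\STATE with probability $1-2/f(N)$, \textbf{reject}
\STATE declare failed every $e$ with $r_e\ge2$
\STATE declare failed every other unmarked $e$ independently with probability $p_e^{1-t_e}$, where $t_e$ is the time at which $e$ came to lie inside one block
\RETURN the set of failed hyperedges
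\end{algorithmic}
\end{algorithm}

In the next theorem, $z$ is the sum of the sizes of the hyperedges. We count operations on real numbers, including the generation of uniform and exponential variables.

\begin{theorem}[Exact sampling at a cost independent of rarity]\label{thm:exact}
Consider a connected hypergraph.
\begin{enumerate}
\item[(a)] Algorithm~\ref{alg:exact} accepts with probability $\ell e^\lambda/\binom v2\ge1/\binom v2$, and an accepted output has law $\QQ$. An exact sample costs $O(v^2z\log^2z)$ operations on average. An estimate of $\ell$ with relative error $\varepsilon$ and confidence $1-\delta$ costs $O(v^2z\log^2z\cdot\varepsilon^{-2}\log(2/\delta))$ operations.
\item[(b)] Suppose that all $p_e$ equal $p$, and let $j\ge1$. Consider the event that some bipartition of the nodes is crossed by at most $j$ working hyperedges. One can sample exactly given this event, and estimate its probability with relative error $\varepsilon$ and confidence $1-\delta$, in expected time polynomial in $z$, $1/\varepsilon$ and $\log(1/\delta)$, uniformly in $p$ and $j$.
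\end{enumerate}
\end{theorem}

In the language of rare-event simulation, part (a) gives an estimator with bounded relative error, and the bound is polynomial in the size of the network. Part (b) extends a result of Karger (1999) from graphs and constant $j$ to hypergraphs and arbitrary $j$.

\section{Summary and Conclusions}

For monotone systems, the error of splitting can be assessed rigorously from its own output. It is enough to record the average number of particles at each level. The largest of these averages bounds the tails of the particle counts, and so gives confidence intervals for $\ell$ and TV bounds for conditional sampling.

The cost is governed by the excess $R$ of the reliability curve, and mixing plays no part. The excess is polynomial for hypergraphs, so GS is an FPRAS for their unreliability. If the hypergraph is available explicitly, the sampling can be made exact.

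Three questions are left open. First, our upper and lower bounds are $R^2$ and $R$, and we do not know the optimal exponent. Second, we have not analyzed the Gibbs kernels of Botev et al.\ (2013), which can undo repairs. Third, two-terminal networks can have exponential excess: for $k$ disjoint two-link paths between the terminals, $R$ tends to $2^k$ as the common failure probability tends to $0$. The certificate remains valid for such networks, but the cost of our algorithm is not polynomial.

\appendix
\section{Proof of the Theorems}

\subsection{Proof of Theorem~\ref{thm:tail}}

For $F\subseteq E$ and $0\le j\le\tau$, let $Z_j(F)$ be the number of retained descendants that a particle in state $F$ has $j$ levels later. We set $Z_0(F)=\Phi(F)$, and $Z_j(F)=0$ if $\Phi(F)=0$. Define
\[
g_j(F)=\EE[Z_j(F)],\qquad y_j(F)=\EE[e^{\theta Z_j(F)}]-1 .
\]
Along one line of descent, the state after $j$ levels has the law of $F\cap X(j/\tau)$. By monotonicity,
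\begin{equation}\label{eq:nbu}
g_j(F)=2^j\,\PP\big(\Phi(F\cap X(j/\tau))=1\big)\le2^ju(j/\tau)=a_j\le A .
\end{equation}

Let $F'$ be a child of $F$, and put $\bar y=\EE[y_{j-1}(F')]$. The two children are independent, so
\[
g_j(F)=2\,\EE[g_{j-1}(F')],\qquad y_j(F)=(1+\bar y)^2-1=2\bar y+\bar y^2 .
\]
We claim that $y_j\le c_jg_j$, where $c_0=e^\theta-1$ and $c_j=c_{j-1}(1+c_{j-1}A/4)$. For $j=0$ this is an equality. If it holds for $j-1$, then $\bar y\le c_{j-1}g_j(F)/2$, and \eqref{eq:nbu} gives
\[
y_j(F)\le c_{j-1}g_j(F)\big(1+c_{j-1}g_j(F)/4\big)\le c_jg_j(F).
\]
The recursion implies $1/c_j\ge1/c_{j-1}-A/4$. Also $1/c_0\ge1/\theta-1/2$ and $B\ge1$. Hence
\[
1/c_l\ge1/\theta-1/2-B/4\ge1/\theta-B .
\]
Taking $F=E$ proves \eqref{eq:mgf}. Since $M_l$ is bounded, we may compare the terms of order $\theta^2$ as $\theta\to0$, which gives $\EE[M_l^2]\le2Ba_l$.

For $0<\theta\le1/(2B)$, inequality \eqref{eq:mgf} gives $\ln\EE[e^{\theta M_l}]\le a_l\theta+2a_lB\theta^2$. From $e^{-x}\le1-x+x^2/2$ for $x\ge0$, we also get $\ln\EE[e^{-\theta M_l}]\le-a_l\theta+a_lB\theta^2$. By Markov's inequality, both probabilities in \eqref{eq:bern} are at most $\exp(-n\theta x+2na_lB\theta^2)$. For $\theta=x/(4B(a_l+x))$ this is at most $\exp(-n\theta x/2)$, which is \eqref{eq:bern}. \qed

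\subsection{Proof of Theorem~\ref{thm:cert}}

Choose $l^*$ with $a_{l^*}=A$. This index is deterministic. Applying \eqref{eq:bern} at $l^*$ with $x=A/2$, we obtain
\begin{equation}\label{eq:low}
\PP(\hat A<A)\le\PP(\bar M_{l^*}\le A/2)\le\exp\Big(-\frac{nA^2/4}{8\tau A\cdot3A/2}\Big)=e^{-n/(48\tau)}\le e^{-\kappa}.
\end{equation}

Let $D=|\bar M_\tau-a_\tau|$. The function $x\mapsto x^2/(a_\tau+x)$ is increasing. By \eqref{eq:bern}, with probability at least $1-2e^{-\kappa}$ we therefore have $D^2\le(8\tau A\kappa/n)(a_\tau+D)$. If also $A\le\hat A$, then
\[
D^2\le\beta(a_\tau+D)\le\beta(\bar M_\tau+2D).
\]
It follows that $D\le\beta+\sqrt{\beta^2+\beta\bar M_\tau}\le2\beta+\sqrt{\beta\bar M_\tau}$. Multiplying by $2^{-\tau}$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We first treat Algorithm~\ref{alg:est}. In stage $\tau$, the quantities $a_l$, $A$ and $B$ refer to trials with $\tau$ levels. Since $\hat A\ge2\bar M_0=2$, every batch of this stage has size $n\ge48\tau\kappa$. Consider the following bad events.
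\begin{enumerate}
\item For one of the three batches and one level $1\le l\le\tau$, we have $\bar M_l\ge2A$. By \eqref{eq:bern} with $x=A$, each of these $3\tau$ events has probability at most $e^{-n/(16\tau)}\le e^{-\kappa}$.
\item The first batch gives $\hat A<A$. By \eqref{eq:low}, this has probability at most $e^{-\kappa}$.
\item We have $\hat A\ge A$, and the second batch gives $\bar M_\tau\ge2$ although $a_\tau\le1$, or $\bar M_\tau<2$ although $a_\tau\ge4$. Given the first batch, the size of the second satisfies $n\ge48B\kappa$. By \eqref{eq:bern}, the probability is at most $e^{-n/(16B)}$ in the first case and $e^{-na_\tau/(48B)}$ in the second. Both are at most $e^{-\kappa}$.
\item We have $\hat A\ge A$ and $a_\tau>1$, and the third batch gives $|\bar M_\tau-a_\tau|>\varepsilon a_\tau$. Here $n\ge48B\kappa/\varepsilon^2$, so the probability is at most $2e^{-n\varepsilon^2/(16B)}\le2e^{-\kappa}$.
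\end{enumerate}
The probability that some bad event occurs in some stage is at most
\[
\sum_{\tau\ge1}(3\tau+4)\frac{\delta}{14\tau^3}\le\frac\delta2\sum_{\tau\ge1}\tau^{-2}<\delta .
\]

Suppose that none occurs. Then the algorithm does not stop while $2^\tau\ell\le1$, and it stops no later than the first stage with $2^\tau\ell\ge4$. Thus $a_\tau<8$ and $\tau\le3L$ in every stage that is visited, and $a_\tau>1$ in the last one. In each visited stage, Lemma~\ref{lem:mean} gives $A\le8R$, and so $A\le\hat A\le4A\le32R$. The absence of the fourth event gives $|\hat\ell-\ell|\le\varepsilon\ell$. This proves \eqref{eq:good}.

A batch of size $n$ makes $2n\sum_{l<\tau}\bar M_l\le4n\tau A\le32n\tau R$ evaluations. The first two batches of a stage therefore cost $O(\tau^2\kappa R^2)$, and the third batch of the last stage costs $O(\tau^2\kappa R^2/\varepsilon^2)$. Summing over the stages gives the stated bound.

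We now treat Algorithm~\ref{alg:sample}. Take $\theta=1/(2B)$, so that $\EE[e^{\theta M}-1]\le2\theta a_\tau$ by \eqref{eq:mgf}. The function $x/(e^x-1)$ is decreasing and is at most $e^{-x/2}$ for $x>0$. Since $b\ge4B\ln(2/\eta)$,
\[
\EE[M;\,M>b]\le\frac b{e^{\theta b}-1}\,\EE[e^{\theta M}-1]\le2a_\tau e^{-\theta b/2}\le\eta a_\tau .
\]
A single trial is therefore accepted with probability $\EE[\min(M,b)]/b\ge(1-\eta)a_\tau/b$. It is accepted with an output in a family $\mathcal S$ with probability
\[
\EE\big[H(\mathcal S)/\max(M,b)\big]\le\EE[H(\mathcal S)]/b=a_\tau\QQ(\mathcal S)/b .
\]
Taking the ratio shows that the output law is at most $\QQ/(1-\eta)$. This law and $\QQ$ then have common mass at least $1-\eta$, so their TV distance is at most $\eta$. The mean number of trials is at most $2b$, and a trial costs at most $2\tau A$ on average. By Wald's identity, the mean cost is at most $4b\tau A=O(R^2L^2\log(1/\eta))$. \qed

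\subsection{Proof of Theorem~\ref{thm:lower}}

Let $p=1/16$. For a set $C\subseteq E$ of size $s\in\{c,c+1\}$, define $\Phi_C(F)=1$ if $|F|\ge d/2$ or $F\supseteq C$. These systems form the family. Our choice of $d$ gives $d/2-s\ge s^2/4$ and $d\ge4s+2$.

We first bound the excess. Put $x=p^t$. If $x\le1/2$, write $\zeta=1-2x$. The Chernoff bound gives
\[
\PP\big(\mathrm{Bin}(d,x)\ge d/2\big)\le(1-\zeta^2)^{d/2}=(2x)^s(1-\zeta^2)^{d/2-s}(1+\zeta)^s\le(2x)^se^{s\zeta-s^2\zeta^2/4}\le e\,(2x)^s .
\]
Hence $u(t)\le e(2x)^s+x^s\le4(2x)^s$. The bound $u(t)\le4(2x)^s$ is trivial if $x>1/2$. Since $\ell\ge p^s$, we obtain $R\le4\cdot2^s\le R_0$ and $L\le4c+5$.

At $t=1$, the Chernoff bound is at most $(4p)^{d/2}=2^{-d}\le p^s/4$. Thus $p^s\le\ell\le1.25\,p^s$. No number is within a factor $2$ of $\ell$ both for a system with $s=c$ and for one with $s=c+1$.

Run the algorithm, for at most $N$ evaluations, on the system that is down exactly when $|F|\ge d/2$. Independently, choose $C$ uniformly among the sets of size $s$. A set $F$ with $|F|<d/2$ contains $C$ with probability at most $2^{-s}$. Except with probability $N2^{-c}$, the run is therefore identical to a run on $\Phi_C$. For each of the two values of $s$, it follows that the output of this one run is a correct estimate for that value with probability at least $3/4-N2^{-c}$. The two events are disjoint, so $N\ge2^c/4=R_0/32$. \qed

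\subsection{Proof of Theorem~\ref{thm:R}}

A cut of weight $\lambda$ fails entirely with probability $e^{-\lambda}$, so $\ell\ge e^{-\lambda}$. Consequently,
\begin{equation}\label{eq:Rlam}
R\le\sup_{0\le t\le1}e^{\lambda t}u(t).
\end{equation}

(a) The union bound over the minimal cuts gives $u(t)\le ce^{-\lambda t}$.

(b) If $\lambda t\le2\ln c$, then $e^{\lambda t}u(t)\le c^2$. Otherwise, the union bound and summation by parts give
\[
u(t)\le\int_1^\infty\lambda t\,e^{-\lambda t\alpha}c^\alpha\,d\alpha=\frac{\lambda t}{\lambda t-\ln c}\,c\,e^{-\lambda t}\le2c\,e^{-\lambda t}\le c^2e^{-\lambda t}.
\]

(c) Partition the nodes into the connected pieces formed by the hyperedges repaired by time $t$, and let $N_t$ be the number of blocks. This partition is a Markov chain. Each hyperedge that meets $r_e\ge2$ blocks merges them at rate $w_e$, which changes $N$ to $N-r_e+1$. Define
\[
f(N)=\binom N{k-1}\binom{N-1}{k-1}.
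\]
Then $f(N)=0$ for $N<k$, and $f(N)\ge k$ for $N\ge k$.

Suppose that $N\ge k$, and choose $k-1$ blocks uniformly at random. The hyperedges with $r_e\ge2$ that meet a chosen block form a cut, because their removal separates each chosen block from all other blocks. The expected weight of this cut is at least $\lambda$, that is,
\[
\sum_{e:\,r_e\ge2}w_e\left(1-\frac{\binom{N-r_e}{k-1}}{\binom N{k-1}}\right)\ge\lambda .
\]
For $r\ge2$,
\[
\frac{f(N-r+1)}{f(N)}=\frac{\binom{N-r}{k-1}}{\binom N{k-1}}\cdot\frac{\binom{N-r+1}{k-1}}{\binom{N-1}{k-1}}\le\frac{\binom{N-r}{k-1}}{\binom N{k-1}} .
\]
Combining the last two displays, we find
\begin{equation}\label{eq:drift}
\sum_{e:\,r_e\ge2}w_e\Big(1-\frac{f(N-r_e+1)}{f(N)}\Big)\ge\lambda .
\end{equation}
Thus $e^{\lambda t}f(N_t)$ is a supermartingale, and $u(t)=\PP(N_t\ge k)\le e^{-\lambda t}f(v)/k$. Now apply \eqref{eq:Rlam}.

(d) Use the same partition process. For $a\ge1$, let $f(N)=N^a$ if $N\ge2$, and $f(1)=0$. Suppose that $N\ge2$, and let $x_e$ be the fraction of blocks that group $e$ links to some other block. The groups with a link leaving a given block form a cut. Averaging over the blocks gives $\sum_ew_ex_e\ge\lambda$. Repairing $e$ leaves at most $N(1-x_e/2)$ blocks. By concavity, $1-(1-x/2)^a\ge(1-2^{-a})x$ on $[0,1]$. The drift of $f(N_t)$ is therefore at most $-(1-2^{-a})\lambda f(N_t)$, and
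\[
u(t)\le v^a\exp\big(-(1-2^{-a})\lambda t\big).
\]
Taking $a=t=1$ gives $\lambda\le2\ln(v/\ell)$. Now take $a=1+\log_2(1+\log_v(1/\ell))$, so that $2^{-a}\lambda\le\ln v$. Then \eqref{eq:Rlam} gives $R\le v^{a+1}$, which implies the claim. \qed

\subsection{Proof of Theorem~\ref{thm:exact}}

(a) For $k=2$, inequality \eqref{eq:drift} says that $\sum_e\alpha_e\le W-\lambda$, so the algorithm is well defined. Since $f(1)=0$, it always has at least two blocks.

Consider a history in which the hyperedges $e_1,\dots,e_i$ merge blocks at times $s_1<\dots<s_i\le1$, with no other merge before time $1$, and which ends with $N\ge2$ blocks. Under the repair process, this history has density
\[
w_{e_1}\cdots w_{e_i}\exp\Big(-\int_0^1W_t\,dt\Big).
\]
In the algorithm, each $w_e$ is replaced by $\alpha_e$, and $W_t$ by $W_t-\lambda$. The ratios of the values of $f$ telescope, so the density is multiplied by $e^\lambda f(N)/f(v)$. After the final acceptance test, the factor is $2e^\lambda/f(v)=e^\lambda/\binom v2$. It does not depend on the history. Hence the acceptance probability is $\ell e^\lambda/\binom v2$, and an accepted history has the law of the true history given failure.

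Given the history of the repair process, a hyperedge that still meets two blocks at time $1$ is unrepaired. Any other hyperedge that caused no merge is unrepaired at time $t_e$, and has no influence on the history afterwards. By the memoryless property, it is still unrepaired at time $1$ with probability $p_e^{1-t_e}$, independently of the others. The output therefore has law $\QQ$.

To implement a trial, keep for each block a search tree of the hyperedges that meet it. When two blocks merge, move the entries of the block with fewer original incidences into the other tree, and decrease $r_e$ whenever $e$ is found in both. There are $O(z\log z)$ moves and at most $z$ decrements, each of cost $O(\log z)$. The weight $\alpha_e$ is $w_e$ times a quadratic polynomial in $r_e$, whose coefficients depend only on $N$. We may therefore draw $e$ in time $O(\log z)$ from a balanced binary tree that stores partial sums of $w_e$, $w_er_e$ and $w_er_e^2$ over the hyperedges with $r_e\ge2$. A trial thus costs $O(z\log^2z)$ operations. The minimum cut computation costs $O(vz+v^2\log v)$.

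On average at most $\binom v2$ trials are needed for one acceptance. By the Chernoff bound, $\lceil3\binom v2\varepsilon^{-2}\ln(2/\delta)\rceil$ trials estimate the acceptance probability, and hence $\ell$, with the required accuracy.

(b) Let $c$ be the smallest number of hyperedges that cross a bipartition. If $j\ge c(1-p)$, the event has probability at least $\PP(\mathrm{Bin}(c,1-p)\le j)\ge1/2$, and crude simulation suffices. Otherwise put
\[
y=\frac{jp}{(c-j)(1-p)}\in(0,1),\qquad p'=p+(1-p)y=\frac{pc}{c-j}.
\]
Suppose that each working hyperedge is \emph{flagged} independently with probability $y$. A hyperedge is then failed or flagged with probability $p'$. Given this, it is flagged with probability $j/c$.

Run Algorithm~\ref{alg:exact} with $p'$ in place of $p$. If it accepts, declare each hyperedge of its output flagged with probability $j/c$, and failed otherwise. By (a), this produces every configuration in which the failed and flagged hyperedges disconnect the hypergraph, with its true probability divided by $\binom v2(p')^c$.

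Next find a bipartition crossed by the smallest number $i$ of working hyperedges, using a deterministic rule that depends only on the failed set. If $i\le j$ and these $i$ hyperedges are all flagged, accept with probability $y^{j-i}$. In all other cases, reject. Given the failed set, the $i$ hyperedges are all flagged with probability $y^i$, and in that case the failed and flagged hyperedges do disconnect the hypergraph. So each failed set $F$ in the event is returned with probability
\[
\PP(X=F)\,\frac{y^j}{\binom v2(p')^c},
\]
and no other set is returned. The sampler is therefore exact, and its acceptance probability is a known multiple of the probability of the event.

The event occurs whenever a fixed bipartition crossed by $c$ hyperedges has exactly $j$ of them working. The acceptance probability is therefore at least
\[
\frac{\binom cj\big((1-p)y\big)^jp^{\,c-j}}{\binom v2(p')^c}=\frac{\PP(\mathrm{Bin}(c,j/c)=j)}{\binom v2}\ge\frac1{(c+1)\binom v2},
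\]
because $j$ is a mode of this binomial law. The cost bounds follow as in (a). \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Aldous D, Vazirani U (1994) ``Go with the winners'' algorithms. \emph{Proc.\ FOCS}.
\item Arief M, Huang Z, Kumar GKS, Bai Y, He S, Ding W, Lam H, Zhao D (2021) Deep probabilistic accelerated evaluation: A robust certifiable rare-event simulation methodology for black-box safety-critical systems. \emph{Proc.\ AISTATS}.
\item Barlow RE, Proschan F (1975) \emph{Statistical Theory of Reliability and Life Testing}. Holt, Rinehart and Winston.
\item Botev ZI, Kroese DP (2012) Efficient Monte Carlo simulation via the generalized splitting method. \emph{Statistics and Computing} 22.
\item Botev ZI, L'Ecuyer P (2019) Sampling conditionally on a rare event via generalized splitting. arXiv:1909.03566.
\item Botev ZI, L'Ecuyer P, Rubino G, Simard R, Tuffin B (2013) Static network reliability estimation via generalized splitting. \emph{INFORMS Journal on Computing} 25.
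\item Bousquet N (2012) Accelerated Monte Carlo estimation of exceedance probabilities under monotonicity constraints. \emph{Annales de la Facult\'e des Sciences de Toulouse} 21.
\item Cen R, Li J, Panigrahi D (2024) Hypergraph unreliability in quasi-polynomial time. \emph{Proc.\ STOC}.
\item Cen R, Li J, Panigrahi D (2025) Network unreliability in almost-linear time. \emph{Proc.\ STOC}.
\item C\'erou F, Delyon B, Guyader A, Rousset M (2019) On the asymptotic normality of adaptive multilevel splitting. \emph{SIAM/ASA Journal on Uncertainty Quantification} 7.
\item Chandrasekaran K, Xu C, Yu X (2021) Hypergraph $k$-cut in randomized polynomial time. \emph{Mathematical Programming} 186.
\item Dean T, Dupuis P (2009) Splitting for rare event simulation: A large deviation approach to design and analysis. \emph{Stochastic Processes and their Applications} 119.
\item Elperin T, Gertsbakh I, Lomonosov M (1991) Estimation of network reliability using graph evolution models. \emph{IEEE Transactions on Reliability} 40.
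\item Ghaffari M, Karger DR, Panigrahi D (2017) Random contractions and sampling for hypergraph and hedge connectivity. \emph{Proc.\ SODA}.
\item Glasserman P, Heidelberger P, Shahabuddin P, Zajic T (1999) Multilevel splitting for estimating rare event probabilities. \emph{Operations Research} 47.
\item Jaffke L, de Lima PT, Masa\v{r}\'ik T, Pilipczuk M, Souza US (2023) A tight quasi-polynomial bound for global label min-cut. \emph{Proc.\ SODA}.
\item Karger DR (1999) A randomized fully polynomial time approximation scheme for the all-terminal network reliability problem. \emph{SIAM Journal on Computing} 29.
\item Karger DR (2017) Faster (and still pretty simple) unbiased estimators for network (un)reliability. \emph{Proc.\ FOCS}.
\item Karp RM, Luby M (1985) Monte-Carlo algorithms for the planar multiterminal network reliability problem. \emph{Journal of Complexity} 1.
\item Klimmek R, Wagner F (1996) A simple hypergraph min cut algorithm. Technical report B 96-02, Freie Universit\"at Berlin.
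\item L'Ecuyer P, Botev ZI, Kroese DP (2018) On a generalized splitting method for sampling from a conditional distribution. \emph{Proc.\ Winter Simulation Conference}.
\item L'Ecuyer P, Rubino G, Saggadi S, Tuffin B (2011) Approximate zero-variance importance sampling for static network reliability estimation. \emph{IEEE Transactions on Reliability} 60.
\item Le Fay Y, Chopin N, Vihola M (2026) On the complexity of standard and waste-free SMC samplers. arXiv:2604.03352.
\item Murray L, Cancela H, Rubino G (2013) A splitting algorithm for network reliability estimation. \emph{IIE Transactions} 45.
\item Provan JS, Ball MO (1983) The complexity of counting cuts and of computing the probability that a graph is connected. \emph{SIAM Journal on Computing} 12.
\end{list}

\end{document}
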